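\documentclass{article}

\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}

\title{Tight Bifactor Bounds for Euclidean Facility Location}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
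\maketitle

\begin{abstract}
In general metrics, the optimal bifactor guarantee for Uncapacitated Facility Location (UFL) is $(\gamma,1+2e^{-\gamma})$. Lee and Shin showed that high-dimensional Euclidean spaces allow a slightly better one. The best known Euclidean guarantee is about $(\gamma,1+1.956e^{-\gamma})$, which gives the unifactor ratio $1.4561$.

We determine the Euclidean threshold for all large $\gamma$. For every $\gamma\ge 250$ we give a $(\gamma,1+(\sqrt3-1)e^{-\gamma})$-approximation, and for every $\gamma\ge1$ we prove that any smaller second factor is NP-hard to achieve. The lower bound comes from a proof of the Johnson Coverage Hypothesis. For every $\gamma\geq 1$ we also give a $(\gamma,1+\frac59e^{1-\gamma})$-approximation. The optimal unifactor ratio of Euclidean UFL therefore lies between $1.2168$ and $1.38$.
\end{abstract}

\section{Introduction}

An instance of Uncapacitated Facility Location (UFL) has facilities $\calF$ with opening costs $f_i\ge0$ and clients $\calC$, all in a metric space. We seek a nonempty $S\subseteq\calF$ minimizing the opening cost $\sum_{i\in S}f_i$ plus the connection cost $\sum_{j\in\calC}d(j,S)$. An algorithm is a \emph{$(\lambda_f,\lambda_c)$-approximation} if its expected cost is at most $\lambda_fF+\lambda_cC$ whenever some solution has opening cost $F$ and connection cost $C$. The case $\lambda_f=\lambda_c$ is the usual (unifactor) ratio, and the case $\lambda_f=1$ is called Lagrangian Multiplier Preserving (LMP).

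General metrics are now well understood. It is NP-hard to beat $(\gamma,1+2e^{-\gamma})$~\cite{GK99,JMS02}. Byrka and Aardal~\cite{BA10} attained this for $\gamma\ge1.6774$, and Li~\cite{Li13} obtained the unifactor ratio $1.488$. A recent rounding theorem of OpenAI~\cite{OAI26}, built on the framework of Byrka et al.~\cite{BGH26a}, gives the LMP ratio $1+2/e+\eps$. Hajiaghayi, Mahdian and Mirrokni~\cite{HMM26} used it to reach the unifactor threshold $1.463\ldots$ exactly.

In \emph{Euclidean UFL}, the facilities and clients are given points of a Euclidean space whose dimension is part of the input. Lee and Shin~\cite{LS25} separated it from the metric problem by a $(\gamma,1+2e^{-\gamma}-\eps)$-approximation for $\gamma\ge1.6774$, with $\eps=3\cdot10^{-42}$ at the endpoint. Byrka et al.~\cite{BGH26b} then obtained the LMP ratio $1.71955$. By augmentation~\cite{MYZ06}, this yields $(\gamma,1+0.71955e^{1-\gamma})$ and the unifactor ratio $1.4561$. The known lower bounds are much weaker. Euclidean UFL is APX-hard~\cite{LS25}. For Euclidean $k$-Median with given candidates, Cohen-Addad, Karthik and Lee~\cite{CKL22} proved NP-hardness of $1.07$, and hardness of $1+(\sqrt3-1)/e$ under their Johnson Coverage Hypothesis.

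Throughout, let $\beta=\sqrt3-1$. Our first result replaces the metric constant $2$ by $\beta$ when $\gamma$ is large.

\begin{theorem}\label{thm:bifactor}
For every $\gamma\ge250$, Euclidean UFL has a randomized polynomial-time $(\gamma,1+\beta e^{-\gamma})$-approximation.
\end{theorem}

A second algorithm improves the best known guarantee for every $\gamma$.

\begin{theorem}\label{thm:unifactor}
For every $\gamma\ge1$, Euclidean UFL has a randomized polynomial-time $(\gamma,1+\frac59e^{1-\gamma})$-approximation. In particular, it has an LMP $\frac{14}9$-approximation and a $1.38$-approximation.
\end{theorem}

The constant $\beta$ in Theorem~\ref{thm:bifactor} is optimal.

\begin{theorem}\label{thm:hardness}
For every $\gamma\ge1$ and $\eps>0$, it is NP-hard to compute a $(\gamma,1+\beta e^{-\gamma}-\eps)$-approximation for Euclidean UFL. In particular, it is NP-hard to achieve any unifactor ratio below the root $1.2168\ldots$ of $\gamma=1+\beta e^{-\gamma}$.
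\end{theorem}

We derive Theorem~\ref{thm:hardness} from the next statement, whose case $|\calS|=k$ is the Johnson Coverage Hypothesis of~\cite{CKL22}. A set of size $z-1$ \emph{covers} the sets of size $z$ that contain it.

\begin{theorem}\label{thm:jch}
For every $\eps>0$ there is an integer $z$ such that, given a family $E$ of $z$-element sets and an integer $k$, it is NP-hard to distinguish the following cases.
\begin{itemize}
\item (Completeness) Some $k$ sets of size $z-1$ cover all of $E$.
\item (Soundness) Every family $\calS$ of sets of size $z-1$ leaves at least an $e^{-|\calS|/k}-\eps$ fraction of $E$ uncovered.
\end{itemize}
\end{theorem}

The results of~\cite{CKL22} that assume this hypothesis thus become NP-hardness results. They include the factors $1+\beta/e-\eps$ for Euclidean $k$-Median and $1+2/e-\eps$ for Euclidean $k$-Means, both with given candidates. The following table compares the bounds on $\lambda_c$ for Euclidean UFL.

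\begin{center}
\begin{tabular}{l|ccc}
 & From \cite{BGH26b} & New algorithm & New hardness\\\hline
$\gamma=1$ (LMP) & $1.7196$ & $1.5556$ & $1.2693$\\
Unifactor & $1.4561$ & $1.38$ & $1.2168$\\
$\gamma=1.6774$ & $1.3655$ & $1.2822$ & $1.1367$\\
$\gamma\ge250$ & $1+1.956e^{-\gamma}$ & $1+\beta e^{-\gamma}$ & $1+\beta e^{-\gamma}-\eps$
\end{tabular}
\end{center}

We do not determine the threshold for $\gamma<250$. The constant $250$ is not optimized, but no analysis against the standard LP can lower it to $1$: the integrality gap at $\gamma=1$ is at least $1.309>1+\beta/e$ (Proposition~\ref{prop:gap}).

\section{High-level Plan}\label{sec:plan}

Both algorithms round a solution of the standard relaxation
\[
\min\ \lambda_f\sum_if_iy_i+\lambda_c\sum_{i,j}d(i,j)x_{ij}
\quad\text{subject to}\quad \sum_ix_{ij}=1,\quad 0\le x_{ij}\le y_i\le1 .
\]
Write $F^*=\sum_if_iy_i$, $C^*_j=\sum_id(i,j)x_{ij}$, $C^*=\sum_jC_j^*$ and $y(U)=\sum_{i\in U}y_i$. It suffices to sample a set $S$ with $\Pr[i\in S]\le\lambda_fy_i$ for all $i$ and $\E\,d(j,S)\le\lambda_cC^*_j$ for all $j$. Besides the LP, the algorithms solve polynomially many convex quadratic programs. We treat square roots and exponentials as exact; finite precision adds an arbitrarily small error.

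Let $\eta=1.01$. We discard facilities with $y_i=0$, assign each client to its nearest unit of $y$, and split facilities into polynomially many co-located copies. Each client $j$ then has sets $\calN_j\subseteq\calF_j$, both initial segments of $\calF$ ordered by distance from $j$, with
\[
y(\calN_j)=1/\eta,\qquad y(\calF_j)=1,\qquad C_j^*=\sum_{i\in\calF_j}y_id(i,j).
\]
Let $R_j=\max_{i\in\calN_j}d(i,j)$. When analyzing a client we put it at the origin, identify facilities with vectors, and write $d_i=\|i\|$. We also write $a_+=\max\{a,0\}$.

\paragraph{Clustered rounding.}
The classical rounding has the following properties.

\begin{lemma}[\cite{CS03,BA10}]\label{lem:cluster}
One can sample $S_0\subseteq\calF$ such that $\Pr[i\in S_0]\le\eta y_i$ for all $i$, $\Pr[S_0\cap U=\emptyset]\le e^{-\eta y(U)}$ for all $U\subseteq \calF$, and always $d(j,S_0)\le3R_j$ for all $j$.
\end{lemma}
\begin{proof}
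Scan the clients by increasing $R_j$, and select $\calN_j$ if it is disjoint from the sets selected so far. In each selected set open exactly one facility, choosing $i$ with probability $\eta y_i$. Open each facility outside these sets with probability $1-e^{-\eta y_i}$. All choices are independent, so the first two claims follow from $1-a\le e^{-a}$. Every $\calN_j$ meets a selected $\calN_{j'}$ with $R_{j'}\le R_j$, which gives the third.
\end{proof}

\paragraph{Where $\sqrt3$ comes from.}
Suppose that all of $\calF_j$ is at distance $1$ from $j$. If none of it opens, $j$ travels through some $s\in\calF_j$ to a \emph{backup} facility near $s$. In a metric this can cost $3$. In Euclidean space, two random points of $\calF_j$ have mean squared distance at most $2$, so the cost is about $1+\sqrt2$ at worst. That worst case needs the backups of $s$ to lie directly away from $j$. We therefore choose backups that are close to $s$ and also \emph{surround} $s$, in the sense that their centroid is near $s$. The two legs are then orthogonal on average, and the squared cost is $1+2=3$. Section~\ref{sec:geom} makes this precise. The argument was suggested by the Markov type $2$ property of Hilbert space~\cite{Bal92}.

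\paragraph{Using an average bound.}
The value $3$ is only an average, and it may be low merely because many backups lie in $\calF_j$ itself. Those backups are useless when $\calF_j$ is closed. In Section~\ref{sec:bifactor} we recover this loss in full, by giving a facility an extra chance to open when few of its backups have opened. For small $\gamma$ there is too little opening mass for this, and Section~\ref{sec:unifactor} uses iterative rounding instead.

\paragraph{The lower bound.}
The indicator vectors of a $z$-set and a $(z-1)$-set are at distance $1$ or at least $\sqrt3$. In Section~\ref{sec:hardness} we transfer a hard coverage instance to such sets. We label the axis-parallel lines of a grid pseudorandomly by vertices of the instance, and keep the grid points whose lines spell out a hyperedge.

\section{Finding Good Backups via Geometry}\label{sec:geom}

\begin{definition}
For a facility $s$, a number $\lambda>0$ and a distribution $\nu$ on facilities, let
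\[
J_{s,\lambda}(\nu)=\E_{i\sim\nu}\|i-s\|^2+\lambda\,\|\E_{i\sim\nu}\,i-s\|^2 .
\]
Let $J'_{s,\lambda}(\nu;\xi)$ be the derivative of $a\mapsto J_{s,\lambda}((1-a)\nu+a\xi)$ at $a=0$.
\end{definition}

The function $J_{s,\lambda}$ is a convex quadratic and does not depend on the choice of origin. One minimizer therefore serves all clients at once, through the following inequality.

\begin{lemma}\label{lem:balance}
For distributions $\nu,\xi$ and $m=\E_{t\sim\xi}\,t$,
\[
\E_{i\sim\nu}\|i\|^2\le\|s\|^2+\E_{t\sim\xi}\|t-s\|^2+\frac{\|(1-\lambda)s+\lambda m\|^2}{2\lambda}-J'_{s,\lambda}(\nu;\xi).
\]
\end{lemma}
\begin{proof}
Let $w=\E_\nu\, i-s$. Then
\begin{align*}
\E_\nu\|i\|^2&=\|s\|^2+2\ip sw+\E_\nu\|i-s\|^2,\\
J'_{s,\lambda}(\nu;\xi)&=\E_\xi\|t-s\|^2-\E_\nu\|i-s\|^2+2\lambda\ip w{m-s-w}.
\end{align*}
Add the two identities and use $2\ip wv-2\lambda\|w\|^2\le\|v\|^2/(2\lambda)$ with $v=(1-\lambda)s+\lambda m$.
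\end{proof}

\subsection{Spread Backups}

For Theorem~\ref{thm:bifactor} we also penalize concentrated distributions. The penalty will pay for a variance term, as the tapered coefficients do in~\cite{OAI26,HMM26}.

\begin{definition}\label{def:spread}
Let $\calP$ be the set of distributions $\nu$ on $\calF$ with $\nu(i)\le\eta y_i$ for all $i$. For $\nu\in\calP$ let $\sigma(\nu)=\sum_i\nu(i)^2/y_i\le\eta$. Put $\Lambda_s=\min_{\calP}J_{s,1}$. The \textbf{spread backup} $\nu_s$ is a minimizer of $J_{s,1}+\frac14\Lambda_s\sigma$ over $\calP$, and $\sigma_s=\sigma(\nu_s)$.
\end{definition}

\begin{lemma}\label{lem:spread}
Let $U$ be a set of facilities within distance $\eta R$ of the origin, with $y(U)\ge1/\eta$. Let $\xi$ be the distribution on $U$ proportional to $y$, and let $Q\ge\max\{R^2,\E_\xi\|t\|^2\}$. Put
\[
\bar\nu=\E_{s\sim\xi}\,\nu_s,\qquad \bar\sigma=\E_{s\sim\xi}\,\sigma_s,\qquad p=\bar\nu(U).
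\]
Then $\E_{i\sim\bar\nu}\|i\|^2\le3Q+R^2(4.2p-\bar\sigma/5)$.
\end{lemma}
\begin{proof}
Let $m=\E_\xi\, t$ and $T_s=Q+2\|s\|^2-2\ip sm+2\|m\|^2$. Since $\E_{s\sim\xi}T_s\le3Q$, it suffices to show for each $s\in U$ that
\begin{equation}\label{eq:per-s}
\E_{\nu_s}\|i\|^2\le T_s+R^2\big(4.2\,\nu_s(U)-\sigma_s/5\big).
\end{equation}

Suppose first that $\Lambda_s\ge0.4Q$. Since $\xi\in\calP$, the optimality of $\nu_s$ gives
\[
-J'_{s,1}(\nu_s;\xi)\le\frac{\Lambda_s}2\Big(\sum_i\frac{\nu_s(i)\xi(i)}{y_i}-\sigma_s\Big)\le\frac{\Lambda_s}2\big(\eta\,\nu_s(U)-\sigma_s\big).
\]
We have $0.4R^2\le\Lambda_s\le J_{s,1}(\xi)\le8\eta^2R^2$ and $4\eta^3<4.2$. Lemma~\ref{lem:balance} with $\lambda=1$ now gives~\eqref{eq:per-s}.

Suppose next that $\Lambda_s<0.4Q$. Comparing $\nu_s$ with a minimizer of $J_{s,1}$ gives $J_{s,1}(\nu_s)\le(1+\eta/4)\Lambda_s\le0.51Q$. Let $w=\E_{\nu_s}i-s$, so that $\|w\|^2\le J_{s,1}(\nu_s)/2$. Using $2\ip sw\le\frac12\|s\|^2+2\|w\|^2$, we obtain
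\[
\E_{\nu_s}\|i\|^2\le\tfrac32\|s\|^2+\tfrac32J_{s,1}(\nu_s)\le\tfrac32\|s\|^2+0.77Q\le T_s-0.23Q .
\]
The last step uses $T_s=Q+\frac32\|s\|^2+2\|m-s/2\|^2$. Since $\sigma_s/5<0.23$, inequality~\eqref{eq:per-s} follows.
\end{proof}

\subsection{Layered Backups}

For Theorem~\ref{thm:unifactor}, the distances within $\calF_j$ may have very different scales. We therefore build the backup in layers and balance each layer separately.

\begin{definition}\label{def:layered}
Let $s\in\calA\subseteq\calF$ with $y(\calA)\ge1$. Give each $i\in\calA$ a supply $y_i$. At time $\ell\in[0,1)$, consume the supply of $i$ at rate $\nu_s^\ell(i)$, where $\nu_s^\ell$ minimizes $J_{s,2/3}$ among all distributions on the facilities with supply left. Start with the point mass at $s$, and change the distribution only when a supply runs out. The \textbf{layered backup} of $s$ is $\kappa_s=\int_0^1\nu_s^\ell\,d\ell$.
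\end{definition}

Thus $\kappa_s$ is a distribution with $\kappa_s(i)\le y_i$ and $\kappa_s(s)=y_s$. It is computed from at most $|\calA|$ quadratic programs. Define
\[
\Gamma(s,t)=\|s\|^2+\|t-s\|^2+\tfrac1{12}\|s+2t\|^2=\tfrac{25}{12}\|s\|^2+\tfrac43\|t\|^2-\tfrac53\ip st .
\]

\begin{lemma}\label{lem:layered}
Let $U\subseteq\calA$ with $y(U)\le1$. Then $[0,y(U))$ can be partitioned into intervals $I_t$ of length $y_t$, one for each $t\in U$, such that $\E_{i\sim\nu_s^\ell}\|i\|^2\le\Gamma(s,t)$ for all $\ell\in I_t$.
\end{lemma}
\begin{proof}
Order $U$ by the times at which the supplies run out, putting last those that never do. Lay out the intervals in this order. The total consumption by time $\ell$ is $\ell$, so $t$ has supply left throughout $I_t$. Hence $J'_{s,2/3}(\nu_s^\ell;\xi)\ge0$ for $\ell\in I_t$, where $\xi$ is the point mass at $t$. Apply Lemma~\ref{lem:balance}.
\end{proof}

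\section{Optimal Bifactor Approximation}\label{sec:bifactor}

We now prove Theorem~\ref{thm:bifactor}. Let $\gamma\ge250$ and $\gamma_1=\gamma-\eta-5>243$. The algorithm computes the spread backups and opens $S=S_0\cup S_1\cup S_2$, sampled as follows.
\begin{enumerate}
\item Sample $S_0$ by Lemma~\ref{lem:cluster}.
\item Independently, draw Poisson variables $N_i$ with means $\gamma_1y_i$. Let $S_1=\{i:N_i>0\}$.
\item For each facility $s$, compute
\[
X_s=\frac1{\gamma_1}\sum_i\frac{\nu_s(i)}{y_i}N_i,\qquad
\phi_s=5\Big(2-X_s-\frac{\sigma_s}{2\gamma_1}\Big)_+ .
\]
Put $s$ in $S_2$ with probability $1-e^{-y_s\phi_s}$, using independent coins.
\end{enumerate}

\begin{lemma}\label{lem:open}
Every facility $s$ satisfies $\Pr[s\in S]\le\gamma y_s$.
\end{lemma}
\begin{proof}
The variable $W=1-X_s$ has mean $0$ and variance $v=\sigma_s/\gamma_1\le1$. Let $c=1-v/2\ge1/2$. Since $(c+W)_+\le c+W+W^2/(4c)$, we get $\E\phi_s\le5(c+v/2)=5$. The three steps therefore open $s$ with probability at most $(\eta+\gamma_1+5)y_s$.
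\end{proof}

Fix a client $j$ at the origin and write $R=R_j$. If $R=0$ then $d(j,S_0)=0$, so assume $R>0$. Let
\[
\Delta^+=\sum_{i\in\calF_j}y_i(d_i-R)_+,\qquad\Delta^-=\sum_{i\in\calF_j}y_i(R-d_i)_+,
\]
so that $C_j^*=R+\Delta^+-\Delta^-$. Let $U=\{i\in\calF_j:d_i\le\eta R\}$ and $u=y(U)$. Then $1/\eta\le u\le1$ and $1-u\le100\Delta^+/R$. Every facility outside $U$ has $d_i\ge R$.

On $U$ we have $d_i^2\le R^2+2.01R(d_i-R)_+$, so Lemma~\ref{lem:spread} applies with $Q=R^2+3R\Delta^+$. We keep its notation $\bar\nu,\bar\sigma,p$. By convexity, $\bar\nu\in\calP$ and $\sigma(\bar\nu)\le\bar\sigma$. Finally, let $\calZ$ be the event $S_1\cap U=\emptyset$, and put
\[
B=\big(\min\{3R,\,d(j,S_1)\}-R\big)_+,\qquad\psi=4.9p-0.067\bar\sigma .
\]
The next lemma bounds the rerouting cost up to a factor $e^{\psi}$. The lemma after it shows that $S_2$ cancels this factor.

\begin{lemma}\label{lem:reroute}
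$\E[B\mid\calZ]\le\beta Re^{\psi}+3\Delta^+$.
\end{lemma}
\begin{proof}
For $r\ge R$, let $W_r=\{i\notin U:d_i\le r\}$ and $a=\bar\nu(W_r)\le 1$. Put $v=\bar\sigma/\gamma_1$. Cauchy--Schwarz gives $a^2\le y(W_r)\bar\sigma$, so
\[
\Pr[d(j,S_1)>r\mid\calZ]=e^{-\gamma_1y(W_r)}\le e^{-a^2/v}\le1-\frac{a^2}{v+a^2}\le1-\frac{a^2}{v+a}\le1-a+v .
\]
Here $1-a=p+\bar\nu(\{i\notin U:d_i>r\})$. Integrating over $r\in[R,3R]$ gives
\[
\E[B\mid\calZ]\le2R(p+v)+\sum_{i\notin U}\bar\nu(i)(d_i-R).
\]
By $d_i\le\frac{d_i^2}{2\sqrt3R}+\frac{\sqrt3}2R$ and Lemma~\ref{lem:spread}, the sum is at most
\[
\frac{3R+9\Delta^++R(4.2p-\bar\sigma/5)}{2\sqrt3}-(1-p)\Big(1-\frac{\sqrt3}2\Big)R .
\]
Collecting terms and using $\gamma_1>243$, we obtain
\[
\E[B\mid\calZ]\le R(\beta+3.35p-0.0495\bar\sigma)+3\Delta^+\le\beta R(1+\psi)+3\Delta^+ .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:boost}
$\E\big[B\cdot\one\{S_2\cap U=\emptyset\}\mid\calZ\big]\le e^{-5u-\psi}\,\E[B\mid\calZ]$.
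\end{lemma}
\begin{proof}
Let $\theta_i=5u\bar\nu(i)/(\gamma_1y_i)\in[0,0.03]$ and $H=\exp(\sum_{i\notin U}\theta_iN_i)$. Given counts $N$ for which $\calZ$ holds,
\[
\Pr[S_2\cap U=\emptyset\mid N]=\exp\Big(-\sum_{s\in U}y_s\phi_s\Big)\le H\exp\Big(-10u+\frac{2.5\bar\sigma}{\gamma_1}\Big).
\]
Weighting the distribution by $H$ keeps the counts independent and Poisson, and multiplies their means by $e^{\theta_i}\ge1$. As $B$ is nonincreasing in the counts, $\E[BH\mid\calZ]\le\E[H]\,\E[B\mid\calZ]$. Moreover, $e^\theta-1\le\theta+0.55\theta^2$ on $[0,0.03]$, so
\[
\ln\E H=\gamma_1\sum_{i\notin U}y_i(e^{\theta_i}-1)\le5u(1-p)+\frac{13.75\bar\sigma}{\gamma_1}.
\]
The total exponent is at most $-5u-5up+16.25\bar\sigma/\gamma_1$. This is at most $-5u-\psi$, because $5u>4.9$ and $16.25/243<0.067$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bifactor}]
By Lemma~\ref{lem:open}, it remains to bound the mean of $D=d(j,S)$. We split it into three parts.

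First consider $\min\{D,R\}$. For $r<R$, the mass $a(r)$ of $\calF_j$ within distance $r$ is at most $1/\eta$. Convexity gives $e^{-\gamma_1a}\le1-1.005a$ on $[0,1/\eta]$. Hence
\[
\E\min\{D,R\}\le\int_0^Re^{-\gamma_1a(r)}\,dr\le R-1.005\Delta^- .
\]

Next suppose that $D>R$ and $S$ meets $U$. Then $S_1\cap\calN_j=\emptyset$, an event of probability $e^{-\gamma_1/\eta}$. Since $\phi_i\le10$, each $i$ opens with probability at most $2\gamma y_i$ conditioned on this event. Therefore
\[
\E\big[(D-R)_+\one\{S\cap U\ne\emptyset\}\big]\le2\gamma e^{-\gamma_1/\eta}\Delta^+ .
\]

Finally suppose that $S$ misses $U$. We always have $(D-R)_+\le B$, and $S_0$ is independent of $(S_1,S_2)$. Lemmas~\ref{lem:cluster}, \ref{lem:reroute} and~\ref{lem:boost}, with $\Pr[\calZ]=e^{-\gamma_1u}$ and $3e^{-\psi}\le4$, give
\[
\E\big[(D-R)_+\one\{S\cap U=\emptyset\}\big]\le e^{-\gamma u}(\beta R+4\Delta^+)\le\beta e^{-\gamma}R+(100\gamma+4)e^{-\gamma/\eta}\Delta^+ .
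\]
The last step uses $e^{-\gamma u}-e^{-\gamma}\le\gamma(1-u)e^{-\gamma u}$.

For $\gamma\geq 250$ we have $(102\gamma+4)e^{-\gamma_1/\eta}\le1$ and $\beta e^{-\gamma}\le0.005$. Adding the three parts,
\[
\E D\le(1+\beta e^{-\gamma})R-1.005\Delta^-+\Delta^+\le(1+\beta e^{-\gamma})C_j^* .\qedhere
\]
\end{proof}

\section{Improved Unifactor Approximation}\label{sec:unifactor}

In this section we prove Theorem~\ref{thm:unifactor}. Let $\alpha=14/9$ and $\tau_0=20/7$.

\paragraph{Framework of \cite{BGH26a,BGH26b}.}
Iterative rounding opens one random facility at a time and removes the facilities that use it as a backup. The procedure and the potential below come from~\cite{BGH26a}, where the backup of $s$ is its nearest unit of mass. Reducing the Euclidean analysis to a pairwise inequality, certified by a positive semidefinite kernel, is an idea of~\cite{BGH26b}.

\paragraph{Our Improvement.}
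We use layered backups instead. Start with $\calA=\calF$ and $S=\emptyset$.
\begin{enumerate}
\item While $Y=y(\calA)\ge1$, perform the following round. Compute $\kappa_s$ with respect to $\calA$ for every $s\in\calA$. Choose $h\in\calA$ with probability $y_h/Y$ and add it to $S$. Remove each $s$ from $\calA$ with probability $\kappa_s(h)/y_h$.
\item Once $y(\calA)<1$, add at most one more facility to $S$, choosing $h\in\calA$ with probability $y_h$. Then remove all of $\calA$.
\end{enumerate}
Each round removes $h$, so there are at most $|\calF|$ rounds. In a round, $s\in\calA$ opens with probability $y_s/Y$ and is removed with probability $1/Y$. The ratio of these probabilities is also $y_s$ in the last step. Since $s$ is removed exactly once, $\Pr[s\in S]=y_s$.

For vectors $s,t$, define
\begin{align*}
M(s,t)&=\inf\Big\{\frac{\Gamma(s,t)}{2\tau}+\frac\tau2-\alpha d_s:\ \tau\ge\tau_0d_s,\ \tau>0\Big\},\\
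c(s,t)&=\Big(\alpha d_s-\frac{\tau_0d_s}2-\frac{d_t^2}{2\tau_0d_s}\Big)_+\qquad(\text{with }c(0,t)=0),\\
G(s,t)&=M(s,t)+c(s,t)-(\alpha d_s-d_t)_+ .
\end{align*}
The proof of the following inequality is in the Appendix.

\begin{lemma}\label{lem:pair}
For every finite family $U$ of vectors with weights $y_s\ge0$, we have $\sum_{s,t\in U}y_sy_tG(s,t)\le0$.
\end{lemma}

Fix a client $j$ at the origin. Let $b=d(j,S)$, with $b=\alpha\max_{i\in\calF}d_i$ while $S$ is empty. Its potential is
\[
\Phi=b-\sum_{s\in\calF_j\cap\calA}y_s(b-\alpha d_s)_+ .
\]
This expression is nondecreasing in $b$, because $y(\calF_j)=1$.

\begin{lemma}\label{lem:potential}
A round does not increase $\Phi$ in expectation.
\end{lemma}
\begin{proof}
Let $U=\{s\in\calF_j\cap\calA:\alpha d_s\le b\}$, $u=y(U)$ and $V=\sum_{s\in U}y_sd_s$. Then $\Phi=\alpha V+(1-u)b$. Let $U'\subseteq U$ be the part that survives the round, and let $\Phi'$ be the new potential. We have
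\begin{align*}
\Phi'&\le\Phi+\sum_{s\in U\setminus U'}y_s\big(\min\{b,d_h\}-\alpha d_s\big)&&\text{if }h\notin U,\\
\Phi'&\le d_h-\sum_{s\in U'}y_s(d_h-\alpha d_s)_+&&\text{if }h\in U.
\end{align*}
For $s\in U$, define $g_s(h)=\min\{b,d_h\}-\alpha d_s$ if $h\notin U$, and $g_s(h)=(d_h-\alpha d_s)_+$ if $h\in U$. Averaging the two bounds gives
\begin{equation}\label{eq:drift}
Y\,\E[\Phi'-\Phi]\le V-u\Phi+\sum_{s\in U}y_s\Big(\E_{h\sim\kappa_s}g_s(h)-\sum_{t\in U}y_t(d_t-\alpha d_s)_+\Big).
\end{equation}

We claim that for every positive $\tau\ge\tau_0d_s$,
\begin{equation}\label{eq:tangent}
g_s(h)\le\frac{d_h^2}{2\tau}+\frac\tau2-\alpha d_s+\one\{h\in U\}\,c(s,h).
\end{equation}
This follows from the AM--GM inequality unless $h\in U$ and $d_h<\alpha d_s$. In that case $g_s(h)=0$. The right side is nonnegative at $\tau=\tau_0d_s$ by the definition of $c$, and it increases with $\tau$ because $\tau\geq\tau_0d_s>d_h$.

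For the layers $\ell\in I_t$ of Lemma~\ref{lem:layered}, average~\eqref{eq:tangent} over $\nu_s^\ell$ and take the infimum over $\tau$. For the layers $\ell\ge u$, use $g_s\le b-\alpha d_s$. Each $h\in U$ has total weight at most $y_h$ over all layers, so
\[
\E_{h\sim\kappa_s}g_s(h)\le(1-u)(b-\alpha d_s)+\sum_{t\in U}y_t\big(M(s,t)+c(s,t)\big).
\]
Substitute this in~\eqref{eq:drift}. The terms outside the double sum add up to
\[
V-u\Phi+(1-u)(ub-\alpha V)=-(\alpha-1)V\le-(\alpha-1)uV=-\sum_{s,t\in U}y_sy_t(\alpha d_s-d_t).
\]
Since $(d_t-\alpha d_s)_++\alpha d_s-d_t=(\alpha d_s-d_t)_+$, the right side of~\eqref{eq:drift} is at most $\sum_{s,t\in U}y_sy_tG(s,t)$. Apply Lemma~\ref{lem:pair}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unifactor}]
Initially $\Phi=\alpha C_j^*$, and at least one round is performed. Given the state before the last step, the expected final distance is at most $b-\sum_{s\in\calF_j\cap\calA}y_s(b-d_s)_+\le\Phi$. Lemma~\ref{lem:potential} thus gives $\E\,d(j,S)\le\alpha C_j^*$.

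For $\gamma>1$ we use the standard augmentation. Give each facility $i$ an independent exponential clock of rate $y_i$, and also open those that ring by time $\gamma-1$. Now $i$ opens with probability at most $\gamma y_i$. With probability $1-e^{1-\gamma}$ some clock in $\calF_j$ rings in time, and the first one to ring has expected distance $C_j^*$. The expected connection cost of $j$ is therefore at most
\[
(1-e^{1-\gamma})C_j^*+e^{1-\gamma}\alpha C_j^*=\big(1+\tfrac59e^{1-\gamma}\big)C_j^* .
\]
The unifactor bound follows from $\frac59e^{-0.38}<0.38$.
\end{proof}

\section{Tight Hardness}\label{sec:hardness}

\subsection{A Partite Coverage Problem}

A Label Cover instance consists of a biregular bipartite graph with sides $A,B$ and a map $\pi_{ab}:\Sigma\to\Sigma'$ on each edge. A labeling of $A$ by $\Sigma$ and of $B$ by $\Sigma'$ satisfies the edge $ab$ if $\pi_{ab}$ sends the label of $a$ to that of $b$. We use the following consequence of the PCP theorem and parallel repetition~\cite{ALM98,Raz98,Fei98}. For every $\delta>0$ there are fixed alphabets for which it is NP-hard to distinguish satisfiable instances from those where every labeling satisfies at most a $\delta$ fraction of the edges.

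Say that $S\subseteq[z]\times\Omega$ \emph{hits} a tuple $\mathbf v\in\Omega^z$ if $(t,v_t)\in S$ for some $t$. The next lemma is Feige's reduction~\cite{Fei98}, in the form that we need.

\begin{lemma}\label{lem:feige}
For every $\eps\in(0,1/3)$ there is $z\ge3$ such that, given $\calE\subseteq\Omega^z$ and an integer $K$, it is NP-hard to distinguish the following cases: some $S$ of size $K$ hits all of $\calE$; or every $S$ misses at least an $e^{-|S|/K}-\eps$ fraction of $\calE$.
\end{lemma}
\begin{proof}
Let $\eps'=\eps/4$ and $M=\ln(1/\eps)$. Choose $q\ge2$ with $(1-1/q)^{qu}\ge e^{-u}-\eps'$ for all $u\in[0,M]$. Let $L=qM/\eps'$, take a Label Cover instance with $\delta=\eps'/(qL)^2$, and put $K=q|A|$.

A \emph{test} consists of a vertex $b\in B$, a sequence $a_1,\dots,a_q$ of its neighbors (repetitions allowed), and a function $\omega:\Sigma'\to[q]$. Take equally many named copies of each test, so that there are at least $MK/\eps'$ in total. Let $\Omega$ consist of $A$ and the names. There are $z=q|\Sigma|+1$ coordinates: one for each $(r,\sigma)\in[q]\times\Sigma$, and one spare. The tuple of a test has $a_r$ in coordinate $(r,\sigma)$ if $\omega(\pi_{a_rb}(\sigma))=r$, and the name of the test in all other coordinates. These tuples are distinct and form $\calE$.

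Given a satisfying labeling $(\sigma_v)$, let $S=\{((r,\sigma_a),a):r\in[q],\,a\in A\}$. It hits each test through the index $r=\omega(\sigma_b)$.

For soundness we may assume $u=|S|/K\le M$. The elements of $S$ that use a name hit at most an $\eps'$ fraction of $\calE$. Let $S_{r,a}=\{\sigma:((r,\sigma),a)\in S\}$. For a random test, $W=\sum_r|S_{r,a_r}|$ has mean at most $qu$, so $\Pr[W>L]\le\eps'$.

Fix $r\ne r'$. Label each $a$ by a random element of $S_{r,a}$. Label each $b$ by choosing a random neighbor $a'$ and projecting a random element of $S_{r',a'}$. (Use arbitrary labels for empty lists.) This labeling satisfies at most a $\delta$ fraction of the edges. Hence the probability that $W\le L$ and $\pi_{a_rb}(S_{r,a_r})$ meets $\pi_{a_{r'}b}(S_{r',a_{r'}})$ is at most $L^2\delta$.

The $q$ projected lists are thus pairwise disjoint except with probability $2\eps'$. When they are, the probability over $\omega$ that no list hits the test is at least $(1-1/q)^W$. By Jensen's inequality, $S$ misses a fraction at least $(1-1/q)^{qu}-3\eps'\ge e^{-u}-\eps$.
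\end{proof}

\subsection{Lifting to the Johnson Graph}

Take an instance from Lemma~\ref{lem:feige}. Let $p$ be the least prime that is at least $\max\{|\Omega|,z^2,2z/\eps\}$. By adding unused symbols, assume $\Omega=\F_p$. Set
\[
m=\lceil(2z/\eps)^2\rceil,\qquad n=2^z(zm+m+2),\qquad X=\F_p^{\,n+z}.
\]
Since $n$ and $z$ are constants, $X^z$ has polynomial size. Identify $x\in X^z$ with the $z$-set $\{(t,x_t):t\in[z]\}$. Deleting its $t$-th element gives a $(z-1)$-set $x_{-t}$, which we call a \emph{line} in direction $t$. Give this line the label
\[
\ell_t(x_{-t})=\sum_{c=1}^n\prod_{r\ne t}x_r[c]+\sum_{r\ne t}x_r[n+t]\ \in\F_p .
\]
The lifted instance is
\[
E=\{x\in X^z:(\ell_1(x_{-1}),\dots,\ell_z(x_{-z}))\in\calE\},\qquad k=K|X|^{z-1}/p .
\]

Let $\mu_{t,v}=p\cdot\one\{\ell_t=v\}$. We need two properties of the labels. The second is the discrepancy bound of Babai, Nisan and Szegedy~\cite{BNS92} for the generalized inner product.

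\begin{lemma}\label{lem:labels}
\textup{(a)} For fixed $x_{-t}$ and uniform $x_t$, the labels $(\ell_r)_{r\ne t}$ are independent and uniform. For uniform $x$, all $z$ labels are independent and uniform.

\textup{(b)} For each $r\ne t$, let $u_r$ be a $[-1,1]$-valued function of $x_{-t}$ that does not depend on $x_r$. Then $\big|\E\,(\mu_{t,v}-1)\prod_{r\ne t}u_r\big|\le p^{1-n/2^z}$.
\end{lemma}
\begin{proof}
The variable $x_t[n+r]$ is a summand of $\ell_r$ and occurs in no other label. This proves the first claim of (a), and shows that each label is uniform. The second claim follows because $\ell_t$ is determined by $x_{-t}$.

For (b), write $\mu_{t,v}-1=\sum_\chi\chi(\ell_t-v)$, summing over the nontrivial additive characters of $\F_p$. Apply Cauchy--Schwarz once for each $r\ne t$. This removes $u_r$ and replaces $x_r$ by two independent copies $x_r^0,x_r^1$. The linear terms of $\ell_t$ cancel because $z\ge3$, and we obtain
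\[
\Big|\E\,\chi(\ell_t)\prod_{r\ne t}u_r\Big|^{2^{z-1}}\le\E\,\chi\Big(\sum_{c=1}^n\prod_{r\ne t}(x_r^0[c]-x_r^1[c])\Big).
\]
The right side factors over $c$. Each factor equals the probability that a product of $z-2$ independent uniform field elements vanishes, which is at most $z/p\le p^{-1/2}$. Take roots and sum over $\chi$.
\end{proof}

To prove soundness, we replace the sparse choice of lines by a dense one, one direction at a time. This follows the transference method of additive combinatorics, in particular its use of polynomial approximation~\cite{GT08} and densification~\cite{CFZ15}.

\begin{proof}[Proof of Theorem~\ref{thm:jch}]
Suppose $S$ has size $K$ and hits all of $\calE$. For each $(t,v)\in S$, take the $|X|^{z-1}/p$ lines in direction $t$ with label $v$. These $k$ lines cover $E$.

For soundness, we may assume that $\calS$ consists of lines, since other sets cover nothing. Let $u=|\calS|/k$ and $\lambda=e^{-u}$. For nonnegative functions $f_{t,v}$ of $x_{-t}$, define
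\[
\Psi(f)=\frac\lambda K\sum_{t,v}(1-\E f_{t,v})+\E_{\mathbf v\in\calE}\,\E_x\prod_tf_{t,v_t}(x_{-t}).
\]
Start with $f_{t,v}=\mu_{t,v}\cdot\one\{x_{-t}\notin\calS\}$. By Lemma~\ref{lem:labels}(a), $\Psi(f)$ equals $\lambda u$ plus the uncovered fraction of $E$. For $t=1,\dots,z$ in turn, we will make all $f_{t,v}$ take values in $\{0,1\}$, increasing $\Psi$ by at most $\eps/z$.

Consider step $t$. Let $w_v=\Pr_{\mathbf v\in\calE}[v_t=v]$ and
\[
h_v(x_{-t})=\E_{\mathbf v\in\calE:\,v_t=v}\ \E_{x_t}\prod_{r\ne t}f_{r,v_r}(x_{-r}),
\]
with $h_v=0$ if $w_v=0$. The factors with $r<t$ are at most $1$, and those with $r>t$ are at most $\mu_{r,v_r}$. Hence $0\le h_v\le1$ by Lemma~\ref{lem:labels}(a). Since $0\le f_{t,v}\le\mu_{t,v}$ and $\E\mu_{t,v}=1$, the terms of $\Psi$ that involve $f_{t,v}$ satisfy
\[
\frac\lambda K+\E\Big[f_{t,v}\Big(w_vh_v-\frac\lambda K\Big)\Big]\ge\E\Big[\mu_{t,v}\min\Big\{w_vh_v,\frac\lambda K\Big\}\Big].
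\]
Replace $f_{t,v}$ by $\one\{w_vh_v<\lambda/K\}$. The left side becomes $\E\min\{w_vh_v,\lambda/K\}$. As $\sum_vw_v=1$, it suffices to show that every $1$-Lipschitz $g:[0,1]\to[0,1]$ satisfies
\begin{equation}\label{eq:transfer}
\big|\E\,(\mu_{t,v}-1)\,g(h_v)\big|\le\eps/z .
\end{equation}

The degree-$m$ Bernstein polynomial of $g$ is within $1/(2\sqrt m)$ of $g$ on $[0,1]$, and the absolute values of its coefficients sum to at most $3^m$. For $a\le m$, expanding the power writes $h_v^a$ as an average of products $\prod_{r\ne t}u_r$, where $0\le u_r\le p^m$ and $u_r$ does not depend on $x_r$. By Lemma~\ref{lem:labels}(b) and $\E|\mu_{t,v}-1|\le2$, the left side of~\eqref{eq:transfer} is at most
\[
\frac1{\sqrt m}+3^mp^{zm}p^{1-n/2^z}\le\frac1{\sqrt m}+\frac1p\le\frac\eps z .
\]

After the last step, let $S_x=\{(t,v):f_{t,v}(x_{-t})=0\}$. Now $\Psi$ is the average over $x$ of $\lambda|S_x|/K$ plus the fraction of $\calE$ missed by $S_x$. By Lemma~\ref{lem:feige}, it is at least
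\[
\min_{a\geq 0}(\lambda a+e^{-a})-\eps=\lambda u+e^{-u}-\eps .
\]
The uncovered fraction of $E$ is therefore at least $e^{-u}-2\eps$. Rescaling $\eps$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hardness}]
We embed the instance of Theorem~\ref{thm:jch} as in~\cite{CKL22} and choose opening costs as in~\cite{GK99,JMS02}. The clients are the indicator vectors of the sets in $E$. The facilities are those of all $(z-1)$-subsets of the ground set. A client is at distance $1$ from a facility that covers it, and at distance at least $\sqrt3$ from all others. Give each facility the cost $\beta e^{-\gamma}|E|/k$.

In the completeness case, a $(\gamma,1+\beta e^{-\gamma}-\eps)$-approximation costs at most $|E|(1+(\gamma+1)\beta e^{-\gamma}-\eps)$. In the soundness case, a solution with $uk$ facilities costs at least
\[
|E|\big(\beta e^{-\gamma}u+1+\beta(e^{-u}-\eps)\big)\ge|E|\big(1+(\gamma+1)\beta e^{-\gamma}-\beta\eps\big),
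\]
since the left side is smallest at $u=\gamma$. As $\beta<1$, the two cases are separated. They remain separated when the opening cost is replaced by a close rational.
\end{proof}

\subsection{An Integrality Gap at \texorpdfstring{$\gamma=1$}{gamma = 1}}

The LP guarantee proved in Section~\ref{sec:bifactor} is false at $\gamma=1$. The example uses the fact that random induced subgraphs inherit the maximum cut value (see~\cite{BHHS11}). We prove the case that we need.

\begin{proposition}\label{prop:gap}
For every $c<(3+\sqrt5)/4=1.309\ldots$, some Euclidean instance has a fractional solution such that every integral solution costs more than $F^*+cC^*$.
\end{proposition}
\begin{proof}
Let $n\to\infty$, $k=n^{12}$ and $\delta=n^{-2}$. The Hamming graph on $[n]^k$ has $N=n^k$ vertices and degree $\Delta=k(n-1)$. Its normalized adjacency matrix $P$ has least eigenvalue $-1/(n-1)$. Keep each vertex independently with probability $\delta$. Let $W$ be the kept set and $M$ the number of edges inside it. By Chebyshev's inequality, $|W|\sim\delta N$ and $M\sim\delta^2N\Delta/2$ with probability $1-o(1)$. By Markov's inequality, with probability at least $3/4-o(1)$, only $o(M)$ of these edges lie in a triangle inside $W$.

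We next bound the cuts of $W$. Use the uniform measure on $[n]^k$ for inner products of functions. Let $\Pi$ project onto the eigenspaces of $P$ with eigenvalues below $-\delta^2$. Since $\operatorname{tr}P^2=N/\Delta$, its rank is at most $\delta^2N$. Let $Z=\sup_h\ip{\one_W}{|h|}$, over unit vectors $h$ in the range of $\Pi$. For a uniformly random sign vector $\zeta$, symmetrization and the contraction principle~\cite{LT91} give
\[
\E Z\le\delta+2\,\E\sup_h\ip{\zeta\one_W}{|h|}\le\delta+2\,\E\|\Pi\zeta\|\le3\delta .
\]
We can thus fix $W$ with all the properties above and $Z\le12\delta$. If $g$ is $\pm1$ on $W$ and zero elsewhere, then $\|\Pi g\|\le Z$, so
\[
\ip g{Pg}\ge-\delta^2\|g\|^2-Z^2/(n-1)=-o(\delta^2).
\]
Hence every cut of $W$ contains at most $(1/2+o(1))M$ edges.

Embed $[n]^k$ by scaled indicator vectors so that squared distance is four times Hamming distance. Put a facility at each $v\in W$, with cost $(\sqrt5-1)\deg_W(v)/2$. Put a client at the midpoint of each edge inside $W$. It is at distance $1$ from both endpoints. If the edge lies in no triangle inside $W$, the parallelogram law puts all other facilities at distance at least $\sqrt5$.

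The solution $y\equiv1/2$ has $F^*=(\sqrt5-1)M/2$ and $C^*=M$. In an integral solution, charge each opening cost equally to the incident edges. A cut edge pays $1+(\sqrt5-1)/2$, and all but $o(M)$ of the other edges pay at least $\sqrt5$. The total is at least $F^*+\big(1+(\sqrt5-1)/4-o(1)\big)C^*$.
\end{proof}

\section{Conclusion}

The bifactor threshold of Euclidean UFL is $1+(\sqrt3-1)e^{-\gamma}$ for every $\gamma\ge250$. Whether the same formula holds for every $\gamma\ge1$ remains open. A positive answer would fix the unifactor threshold at $1.2168\ldots$. By Proposition~\ref{prop:gap}, it would need a stronger lower bound than the standard LP near $\gamma=1$. It would also be interesting to combine balanced backups with the potential of~\cite{OAI26}, and to extend Theorem~\ref{thm:unifactor} to Euclidean $k$-Median.

\appendix
\section{Appendix}

\subsection{Postponed Proof of Lemma~\ref{lem:pair}}

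Let $H(s,t)=\ip st/\max\{d_s,d_t\}$, with $H(0,0)=0$. This kernel is positive semidefinite:
\[
\sum_{s,t\in U}y_sy_tH(s,t)=\int_0^\infty\Big\|\sum_{s\in U:\,d_s\le r}y_s\,s\Big\|^2\frac{dr}{r^2}\ge0 .
\]
It therefore suffices to prove, for all $s,t$, that
\begin{equation}\label{eq:pair}
G(s,t)+G(t,s)+\tfrac34H(s,t)\le0 .
\end{equation}
This is trivial when $s=t=0$. Otherwise, by symmetry and homogeneity, assume that $d_s=1$ and $t=\rho\,t_0$, where $t_0$ is a unit vector and $\rho\in[0,1]$. Fix $s$ and $t_0$, and let $\theta=\ip s{t_0}\in[-1,1]$. Then $H(s,t)=\rho\theta$.

Note that $\alpha-\tau_0/2=\frac8{63}<\frac7{40}=1/(2\tau_0)$, which gives $c(t,s)=0$. Taking $\tau=\tau_0$ in $M(s,t)$, we have
\begin{align*}
G(s,t)\le P_1(\rho)&:=\tfrac7{40}\Gamma(s,t)+\max\big\{-\tfrac7{40}\rho^2,\,-\tfrac8{63}\big\}-\alpha+\rho,\\
G(t,s)=P_2(\rho)&:=\inf_{\tau\ge\tau_0\rho,\ \tau>0}\Big\{\frac{\Gamma(t,s)}{2\tau}+\frac\tau2\Big\}-\alpha\rho-(\alpha\rho-1)_+ .
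\end{align*}
The coefficient of $\rho^2$ in $\Gamma(s,t)$ is $\frac43>1$, so $P_1$ is a maximum of two convex quadratics. The quantity $\Gamma(t,s)$ is a sum of squared norms of affine functions of $\rho$. Hence $\Gamma(t,s)/\tau$ is jointly convex in $(\rho,\tau)$, and the infimum in $P_2$ is convex in $\rho$.

It follows that $P_1+P_2+\frac34\rho\theta$ is convex on each of $[0,\frac9{14}]$ and $[\frac9{14},1]$, so only the three endpoints need checking. In $P_2$, take $\tau=2/\sqrt3$ at $\rho=0$, and $\tau=\tau_0\rho$ at the other two points. This gives the following upper bounds.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
\rho&P_1&P_2&P_1+P_2+\frac34\rho\theta\\\hline
0&-1.190&1.155&-0.035\\
\frac9{14}&-0.524-\frac3{16}\theta&0.516-\frac7{24}\theta&-0.008+\frac1{336}\theta\\
1&-0.084-\frac7{24}\theta&-0.084-\frac7{24}\theta&-0.168+\frac16\theta
\end{array}
\]
Each entry of the last column is negative for $|\theta|\le1$. This proves~\eqref{eq:pair}. \qed

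\end{document}
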